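# Lattices in products and groups of area-preserving homeomorphisms of the disc

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a cocompact irreducible lattice in a product of simple Lie groups and boundary-transitive simple groups of tree automorphisms can act on the closed disc by area-preserving homeomorphisms only through a finite group. Neither differentiability nor property (T) is assumed. The proof uses a limit of Burau representations in which the punctures are replaced by the invariant measure.

**Subject classification:** primary 57S25, 22E40; secondary 37E30, 46C20.

## Introduction

Zimmer's programme predicts that lattices of higher rank have no unexpected actions in low dimension. The results closest to ours are of three kinds.

(a) On the circle, lattices in Lie groups were treated by Ghys [Gh] and Deroin–Hurtado [DH]. For general products, Navas [Na] proved superrigidity of cocycles of class $C^{1+\tau}$, $\tau>1/2$, and Bader–Furman–Shaker [BFS] dealt with homeomorphisms.

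(b) For area-preserving diffeomorphisms of surfaces, Polterovich [Po] and Franks–Handel [FH] obtained finiteness theorems for non-uniform lattices by means of unipotent elements.

(c) Cocompact lattices in simple groups of higher rank are covered by Brown–Fisher–Hurtado [BFH]. Recently Lee and Miller [LM] proved that smooth area-preserving actions of discrete Kazhdan groups on closed surfaces are finite.

The results in (b) and (c) require differentiability. Those in (a) do not pass directly to the disc, because its group of homeomorphisms fixing the boundary is not left-orderable [Hy]. We prove a two-dimensional theorem for homeomorphisms, for groups which need not have torsion, distorted elements or property (T).

Throughout, $G=G_1\times\cdots\times G_k$ with $k\ge2$, and each $G_i$ is of one of two types:

- a *Lie factor*: a noncompact connected simple Lie group with trivial centre;
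- a *tree factor*: a closed, noncompact, topologically simple group of automorphisms of a locally finite tree with all degrees at least $3$, acting 2-transitively on the boundary.

We denote by $\Gamma$ a cocompact lattice in $G$ which is *irreducible*, meaning that it projects densely to every proper subproduct. An *area* is a finite Borel measure without atoms which is positive on nonempty open sets.

**Theorem A.** *Every action of $\Gamma$ on the closed disc by homeomorphisms preserving an area has finite image. If the action fixes the boundary pointwise, it is trivial.*

This covers all cocompact irreducible lattices in $\mathrm{PSL}_2(\mathbb R)^a\times\mathrm{PSL}_2(\mathbb C)^b$, $a+b\geq 2$. It also covers the finitely presented torsion-free simple groups of Burger and Mozes [BM], whose area-preserving actions on the disc are therefore trivial.

Finiteness of the area is needed, as the action of $\mathrm{PSL}_2(\mathbb R)$ on the Poincaré disc shows. Irreducibility is needed, since a product of surface groups maps onto $\mathbb Z$. The disc cannot be replaced by the sphere, since some of these lattices embed densely in $\mathrm{SO}(3)$.

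**Corollary.** *An area-preserving action of $\Gamma$ on a compact connected planar surface or on the Möbius band has finite image. The same holds on the sphere if the action preserves a continuum other than a point or the whole sphere.*

As in [Na], we attach a linear object to the action and apply superrigidity to it. The Liouville cocycle used there involves derivatives. Our substitute is the following. The *index* of a Hermitian form is the largest dimension of a positive definite subspace.

**Theorem B.** *Let $\mu$ be a probability measure without atoms on the closed disc $D$, and let $\mathcal H$ be the group of homeomorphisms preserving $\mu$ and fixing $\partial D$ pointwise. Let $p\ge1$ be an integer and $M=(p-\frac12)\pi$. There are a complex $\mathcal H$-module $E$ and invariant Hermitian forms $Q_t$ on $E$, $0\le t\le M$, all of index $p$ and pointwise continuous in $t$, with the following properties.*

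1. *$\mathcal H$ fixes pointwise a $Q_0$-positive subspace of dimension $p$.*
2. *To each closed topological disc $B\subset D$ with $t\mu(\operatorname{int}B)>n\pi$ one can attach an $n$-dimensional $Q_t$-positive subspace $P_B$. The subspaces $gP_B$ and $g'P_{B'}$ are orthogonal whenever $gB\cap g'B'=\emptyset$. If $g$ is the identity on $B$, it acts on $P_B$ by a scalar, modulo the kernel of $Q_t$.*

For finitely many punctures, the Hermitian form goes back to Squier [Sq], and its signature is studied in [Th, Mc]. Gambaudo and Ghys [GG] applied signatures of braids to area-preserving diffeomorphisms. Here we keep the total weight of the punctures fixed as their number grows. The index then stays constant, and the limit exists for arbitrary homeomorphisms.

When $G$ has rank one factors, the trivial representation of $\Gamma$ can have nontrivial deformations of finite index [BIM, MP]. We show that certain arguments of eigenvalues, which we call phases, cannot be deformed. By property 1 they are trivial for all $t$. For large $p$ this contradicts property 2.

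Section 1 collects the tools, and Theorem B is proved in §2. In §3 we study representations of $\Gamma$ of finite index. Theorem A is proved in §4 for actions fixing the boundary, and in §5 in general.

**Remark.** The deformation in Theorem B brings in mass from outside the disc. We do not settle the case of closed surfaces, nor that of positive genus.

## 1. Preliminary facts

### 1.1. Pontryagin spaces

We refer to [IKL] for the basic theory, and write $Q(x)=Q(x,x)$. Let $Q$ have finite index $p$, let $P$ be a positive subspace of dimension $p$, and let $x_P$ be the orthogonal projection of $x$ to $P$. Then

$$\|x\|^2=2Q(x_P)-Q(x)\tag{1}$$

defines a Hilbert seminorm with $|Q(x,y)|\le\|x\|\|y\|$. The separated completion $V$ is a *Pontryagin space*, and its topology does not depend on $P$. We give its group of isometries $U(V)$ the strong operator topology.

A nonnegative subspace has dimension at most $p$, and is *maximal* if it has dimension $p$. The maximal ones are the graphs of the contractions $P\to P^\perp$. By the Pontryagin–Iohvidov theorem, each element of $U(V)$ preserves one of them.

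Let a group act on $V$, and let $N$ be a maximal invariant totally isotropic subspace. Every closed invariant subspace of $N^\perp/N$ is nondegenerate, and so has an orthogonal complement. After splitting off a maximal invariant negative subspace $V^-$, we get an orthogonal sum

$$N^\perp/N=W_1\oplus\cdots\oplus W_r\oplus V^-,\tag{2}$$

where the $W_j$ are topologically irreducible and have nonzero index.

For separable $V$, the positive subspaces of dimension $p$ form a complete CAT(0) symmetric space $X(V)$ of finite telescopic dimension. Each point at infinity determines a flag of nonzero isotropic subspaces [Du]. Compact subgroups of $U(V)$ have fixed points in $X(V)$.

**Lemma 1.1.** *If an amenable locally compact group acts continuously on a separable $V$, a subgroup of finite index preserves a maximal nonnegative subspace.*

**Proof.** Choose $N$ maximal among the isotropic subspaces whose stabiliser has finite index. This stabiliser fixes no point at infinity of $X(N^\perp/N)$, so it preserves a flat [CL, Theorem 1.6]. The translations along a flat of positive dimension have finitely many nontrivial weight spaces, which are isotropic. By maximality of $N$ the flat is thus a point. Take the preimage in $N^\perp$ of the corresponding subspace. ∎

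### 1.2. Phases

Let $g\in U(V)$ preserve a maximal nonnegative subspace $L$. The *phases* of $g$ are the $p$ numbers $\lambda/|\lambda|$, where $\lambda$ runs over the eigenvalues of $g|_L$ with multiplicity.

**Lemma 1.2.** *The phases do not depend on $L$, and they are continuous on $U(V)$. If a linear automorphism $g$ of a vector space $E$ preserves a pointwise continuous family of forms $Q_t$ of constant index $p$, its phases are continuous in $t$.*

**Proof.** Let $L'$ be another choice. A vector $x\in L\cap L'^\perp$ is null, since $L'^\perp$ is nonpositive. Hence $x\in L^\perp$, and $x\in L'$ by maximality. By symmetry, $L\cap L'^\perp=L'\cap L^\perp=:L_0$. Thus $Q$ pairs $L/L_0$ perfectly with $L'/L_0$. The eigenvalues on these two spaces correspond by $\lambda\mapsto1/\bar\lambda$, which preserves arguments.

Let $t_n\to t$, and let $e_1,\dots,e_p\in E$ span a $Q_t$-positive subspace $P$. For large $n$, choose an invariant maximal nonnegative subspace for $Q_{t_n}$, with basis $(f_j^n)$ projecting to $(e_j)$. By (1), the norms of these vectors are bounded. Along an ultrafilter, the functionals $Q_{t_n}(f_j^n,\cdot)$ converge on $E$ to $Q_t(f_j,\cdot)$, where $f_j$ lies in the completion and projects to $e_j$.

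The span of the $f_j$ is nonnegative, by lower semicontinuity of the norm. The matrices of $g$ in the bases $(f_j^n)$ converge, as one sees by pairing with the $e_l$. Their limit describes the action of $g$ on the $f_j$. This proves continuity in $t$, and the same argument gives continuity on $U(V)$. ∎

In (2), the phases on $V$ are those on the $W_j$ together with the arguments of the eigenvalues on $N$. Applying this to a cyclic group shows that the argument of any eigenvalue of modulus different from $1$ is a phase, since its eigenvectors are null.

### 1.3. The superrigidity theorems

The group $\Gamma$ is finitely generated, and its subgroups of finite index are again irreducible. We write $\gamma_i$ for the projection of $\gamma$ to $G_i$. The following results hold for cocompact irreducible lattices in products of compactly generated second countable groups.

**(S1)** (Shalom [Sh]) *Every homomorphism $\Gamma\to\mathbb R$ extends continuously to $G$. The first reduced cohomology of a unitary representation of $\Gamma$ is the sum, over $i$, of that of $G_i$ in the subrepresentation which extends continuously through $G_i$.*

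**(S2)** (Monod [Mo]; see also [BF]) *Every Zariski-dense homomorphism from $\Gamma$ to a noncompact adjoint simple Lie group extends continuously through some $G_i$.*

**(S3)** (Monod [Mo, Theorem 6], with [CL, Proposition 1.8]) *Let $\Gamma$ act on a complete CAT(0) space of finite telescopic dimension without fixing a point at infinity. Then it preserves a nonempty closed convex subset which splits equivariantly as $Z_1\times\cdots\times Z_k$, and its action on $Z_i$ extends continuously through $G_i$.*

Our factors have no nontrivial continuous homomorphisms to $\mathbb R$ or to $\mathrm U(n)$. By (S1), all finite index subgroups of $\Gamma$ have finite abelianisation, and their first cohomology vanishes in finite-dimensional unitary representations. By Weil's local rigidity criterion, each has only finitely many conjugacy classes of homomorphisms to a given $\mathrm{PU}(n)$.

The real Zariski closure of a finite-dimensional semisimple representation of $\Gamma$ therefore has semisimple identity component. Applying (S2) to its simple factors, we find a normal subgroup $\Gamma'$ of finite index on which every irreducible summand is projectively of the form

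$$\sigma_0(\gamma)\otimes\sigma_1(\gamma_1)\otimes\cdots\otimes\sigma_k(\gamma_k).\tag{3}$$

Here $\sigma_0$ is a projective unitary representation of $\Gamma'$. For $i\ge1$, $\sigma_i$ is a continuous projective representation of $G_i$, and it is trivial for tree factors.

## 2. A Burau representation for measures without atoms

We work in the strip $\Sigma=\mathbb R\times[0,1]$, with measures $\nu$ of mass $M=(p-\frac12)\pi$ compactly supported in its interior. A *cut* is a simple arc from the lower boundary to the upper one which meets $\partial\Sigma$ only at its endpoints. For a $\nu$-null cut $\delta$, let $s(\delta)$ be the mass on its left. Two cuts are *nested* if their left sides are nested. We shall construct a form for which nested cuts satisfy

$$Q(\delta,\delta')=\sin|s(\delta)-s(\delta')|.\tag{4}$$

### 2.1. Finitely many punctures

Given $s_0<\cdots<s_r$, call $c\in\mathbb C^{r+1}$ *balanced* if $\sum c_je^{is_j}=\sum c_je^{-is_j}=0$.

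**Lemma 2.1.** *Suppose that neither $\ell=s_r-s_0$ nor any gap $d_j=s_j-s_{j-1}$ lies in $\pi\mathbb Z$. The matrix $(\sin|s_j-s_l|)$ is nondegenerate. Its index on balanced vectors is $\lfloor\ell/\pi\rfloor-\sum\lfloor d_j/\pi\rfloor$, and its total index is one more.*

**Proof.** The first and last basis vectors span a nondegenerate plane of index one, whose orthogonal complement consists of the balanced vectors. For balanced $c$, the function $u(s)=\sum c_j\sin|s-s_j|$ is supported in $[s_0,s_r]$, and $u''+u$ is the measure with mass $2c_j$ at $s_j$. Hence the value of the form at $c$ is
$$\tfrac12\int(|u|^2-|u'|^2).$$
On $H_0^1$ of an interval of length $d\notin\pi\mathbb Z$, this integral form is nondegenerate of index $\lfloor d/\pi\rfloor$. Our functions $u$ make up the orthogonal complement of $\bigoplus H_0^1(s_{j-1},s_j)$ in $H_0^1(s_0,s_r)$, and the lemma follows. ∎

Suppose that $\nu$ is supported on a set $A$ of $r$ points. Let $\Pi$ be the fundamental group of $\Sigma\setminus A$ with all of $\partial\Sigma$ collapsed to one point. It is freely generated by any *complete chain*: disjoint cuts $\delta_0,\dots,\delta_r$, ordered from left to right, with exactly one atom between consecutive cuts.

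The function $s$ extends to a homomorphism $\Pi\to\mathbb R$, given by weighted intersection numbers with rays going from the atoms to the right. Fix a complete chain. There is a unique map $v:\Pi\to\mathbb C^{r+1}$ sending it to the standard basis and satisfying

$$v(\alpha\beta)=e^{-is(\beta)}v(\alpha)+e^{is(\alpha)}v(\beta),\tag{5}$$

because this rule says that $e^{is}v$ is a crossed homomorphism.

**Lemma 2.2.** *There is a unique Hermitian form $Q_\nu$ on $\mathbb C^{r+1}$ for which the vectors $v(\delta)$ satisfy (4) for all nested cuts avoiding $A$.*

**Proof.** Define the form by (4) on the fixed chain. Up to homotopy, any two nested cuts belong to a complete chain. Since half twists generate the braid group, any two complete chains are related by moves which replace $\delta_j$ by $\delta_{j+1}\delta_j^{-1}\delta_{j-1}$ or by $\delta_{j-1}\delta_j^{-1}\delta_{j+1}$. It suffices to check that these moves preserve (4).

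Put $s_j=s(\delta_j)$, $v_j=v(\delta_j)$, $a=s_j-s_{j-1}$ and $b=s_{j+1}-s_j$. For the first move, the new cut has $s'=s_{j-1}+b$ and
$$v'=e^{ia}v_{j+1}-e^{i(a+b)}v_j+e^{ib}v_{j-1}.$$
Substituting $e^{\pm is_l}$ for $v_l$ in the right side gives $e^{\pm is'}$. Hence $Q_\nu(v',v_l)=\sin|s'-s_l|$ for $l\ne j$. Moreover,
$$Q_\nu(v')=-\sin2b+2\cos(a-b)\sin(a+b)-\sin2a=0.$$
The second move has the complex conjugate coefficients. ∎

We write $Q_\nu(\delta,\delta')$ for $Q_\nu(v(\delta),v(\delta'))$. By uniqueness, $Q_{h_*\nu}(h\delta,h\delta')=Q_\nu(\delta,\delta')$ for every homeomorphism $h$ compactly supported in the interior of $\Sigma$. If all atoms have mass less than $\pi$, the index is $p$, by Lemma 2.1.

### 2.2. Passing to the limit

Let $\nu$ now have no atoms. A *fine chain* is a finite family of disjoint polygonal null cuts along which $s$ increases from $0$ to $M$ with gaps in $(0,\pi)$.

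Every null cut $\delta$ is disjoint from some fine chain. Indeed, straighten $\delta$ by the Schoenflies theorem. Only countably many lines have positive measure, so we can choose a point outside $\Sigma$, on the line of $\delta$, which lies on none of them. The pencil through this point sweeps out $\Sigma$ by disjoint null cuts, along which $s$ is continuous. In the original coordinates, the region between any two of these cuts contains a polygonal null cut avoiding any given countable set.

This gives the fine chain. It also gives polygonal cuts $\tilde\delta$, disjoint from the chain and from $\delta$, with $|s(\tilde\delta)-s(\delta)|$ arbitrarily small.

**Proposition 2.3.** *Let $\delta,\delta'$ be null cuts. Let $\nu_n\to\nu$ weakly, where the $\nu_n$ are finitely supported, have mass $M$, and give no mass to $\delta\cup\delta'$. Then $Q_{\nu_n}(\delta,\delta')$ converges.*

**Proof.** Write $Q_n=Q_{\nu_n}$. All auxiliary cuts are chosen null and disjoint from the atoms of all the $\nu_n$.

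Suppose first that both cuts are polygonal. Choose a small closed disc inside each of the finitely many components of their complement. A homeomorphism fixing both cuts moves all atoms of $\nu_n$ into these discs, and does not change $Q_n(\delta,\delta')$. In the complement of the discs, $\delta$ and $\delta'$ are fixed words in a chain of cuts separating the discs. By (4) and (5), $Q_n(\delta,\delta')$ is a continuous function of the masses of the components. These masses converge.

In general, take a fine chain $\mathcal C$ disjoint from $\delta$. Its Gram matrices converge to a nondegenerate matrix of index $p$. For large $n$, its orthogonal complement is therefore negative definite. Consequently, for a constant $C$ independent of $n$, the formula
$$\|x\|_n^2=C\sum_{\eta\in\mathcal C}|Q_n(x,\eta)|^2-Q_n(x)$$
defines a norm with $|Q_n(x,y)|\le\|x\|_n\|y\|_n$.

By (4), $\|\delta\|_n$ is bounded. By the polygonal case, so is $\|\eta\|_n$ for every polygonal $\eta$. Hence $Q_n(\delta,\eta)$ is bounded. The same holds with $\delta'$ in place of $\delta$, and so $\|\delta'\|_n$ is bounded too.

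Take $\tilde\delta$ as above, with $|s(\tilde\delta)-s(\delta)|<\varepsilon$. Formula (4) gives $\limsup\|\delta-\tilde\delta\|_n^2=O(\varepsilon)$. Therefore
$$\limsup_n|Q_n(\delta,\delta')-Q_n(\tilde\delta,\delta')|=O(\sqrt\varepsilon).$$
This proves convergence when one of the two cuts is polygonal, and then, applied again, in general. ∎

Interlacing sequences shows that the limit $Q_\nu(\delta,\delta')$ does not depend on $(\nu_n)$. By a diagonal argument, it is weakly continuous in $\nu$ as long as the cuts remain null. It satisfies (4), and it is invariant under the homeomorphisms preserving $\nu$ which are compactly supported in the interior. On formal linear combinations of null cuts it has index at most $p$, being a limit of forms of index $p$. A fine chain shows that the index equals $p$.

### 2.3. Proof of Theorem B

Place $D$ in the interior of $\Sigma$, and extend the elements of $\mathcal H$ by the identity. Let $\mu'$ be normalised Lebesgue measure on a square lying entirely to the right of $D$. Put
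$$\nu_t=t\mu+(M-t)\mu'.$$
Let $E$ have as a basis the cuts which are null for $\mu+\mu'$, and let $Q_t=Q_{\nu_t}$. All auxiliary cuts can be chosen in $E$. The forms are thus invariant, continuous in $t$, and of index $p$. For $t=0$ there is a fine chain of vertical cuts avoiding $D$, which proves property 1.

Say that a vector is *carried by* a closed disc $B$ if it is a balanced combination $x=\sum c_j\delta_j$ of cuts $\delta_j=\alpha\kappa_j\beta$, where the tails $\alpha,\beta$ do not depend on $j$, and the $\kappa_j$ are arcs in $B$ with endpoints on $\partial B$.

To compute with such vectors, choose the approximating measures so that the finitely many relevant values of $s$ are unchanged. By (5) and the balancing condition, all $\alpha',\beta'\in\Pi$ satisfy

$$\sum c_jv(\alpha'\delta_j\beta')=e^{i(s(\alpha')-s(\beta'))}\sum c_jv(\delta_j).\tag{6}$$

So a change of tails only multiplies the vector by a scalar of modulus one.

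If two vectors are carried by disjoint discs, change their tails so that all cuts of one lie to the left of all cuts of the other. By (4) and the balancing condition they are orthogonal, and this passes to the limit.

If $g$ is the identity on $B$, it only changes the tails. Pass to a subsequence along which the scalar in (6) converges to some $\zeta$. Then $gx-\zeta x$ is null and orthogonal to a fine chain, so it lies in the kernel of $Q_t$.

Finally, let $\nu_t(\operatorname{int}B)>n\pi$, and choose coordinates in which $B$ is a rhombus. Take a slightly smaller rhombus, still of mass greater than $n\pi$, whose top and bottom vertices lie on no line of positive measure for $\mu+\mu'$. Sweep it out by two-segment arcs joining these vertices, and add common null tails. The resulting cuts are nested, and their values of $s$ fill an interval of length greater than $n\pi$. By Lemma 2.1, their balanced combinations contain a positive subspace $P_B$ of dimension $n$. This proves property 2. ∎

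## 3. Representations of the lattice

### 3.1. Reduction to one factor

Let $\rho:\Gamma\to U(W)$ be irreducible of index $q\ge1$. We say that $\rho$ is *attached to $G_i$* if the closure $H$ of $\{(\gamma_i,\rho(\gamma))\}$ in $G_i\times U(W)$ projects properly onto $G_i$.

The kernel $C$ of this projection is then compact, so it preserves a positive subspace $P$ of dimension $q$. The $\Gamma$-translates of $P$ span a dense subspace, and each is isomorphic to $P$ as a $C$-module, by orthogonal projection. Hence $C$ embeds in $\mathrm U(P)$, and its elements have the same minimal polynomials on $W$ as on $P$.

**Proposition 3.1.** *If $W$ is infinite-dimensional, $\rho$ is attached to some factor.*

**Proof.** Irreducibility excludes fixed points in $X(W)$ and at infinity. Let $Z=\prod Z_i$ be given by (S3). We claim that exactly one $Z_i$ is not a point.

Otherwise, $Z=Y\times Y'$ equivariantly, where neither factor is a point. For $z\in Z$, let $J_z$ be the identity on the subspace $z$ and minus the identity on $z^\perp$. The transvection $T=J_zJ_{z'}$ is diagonalisable with positive eigenvalues, and $T-1$ has finite rank.

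A segment in $Y$ and a segment in $Y'$ span a flat rectangle. Hence a transvection $T$ in the direction of $Y$ does not depend on the $Y'$-coordinate, and it commutes with every transvection $T'$ in the direction of $Y'$.

The ranges of the operators $T'-1$ span a nonzero $\Gamma$-invariant subspace, which is dense. So a finite sum $F$ of these ranges contains a positive subspace of dimension $q$. Every $T$ preserves $F$. On the negative definite space $F^\perp$, the operator $T$ is unitary with positive spectrum, hence trivial. Thus the ranges of all the $T-1$ lie in $F$. They span a nonzero finite-dimensional $\Gamma$-invariant subspace, a contradiction.

We therefore have $Z=Z_i$ for some $i$. When $\gamma_i$ stays in a compact set, so do the points $\gamma^{\pm1}z$ for each $z\in Z$. The operators $\rho(\gamma)^{\pm1}$ are then uniformly bounded, and the images of any vector of the subspace $z$ form a relatively compact set. These subspaces span a dense subspace of $W$, so the operators form a relatively compact subset of $U(W)$. The projection $H\to G_i$ is thus proper. It is onto because its image is dense. ∎

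### 3.2. The phases take countably many values

**Lemma 3.2.** *Let $\sigma$ be a continuous representation on a separable Pontryagin space.*

1. *For the universal cover of a Lie factor, the exponentials of hyperbolic and of nilpotent elements of the Lie algebra have all phases equal to $1$.*
2. *For a finite central extension of a tree factor, all phases are roots of unity.*

**Proof.** Recall that generalised eigenspaces of an isometry, with eigenvalues $\lambda$ and $\lambda'$, are orthogonal unless $\lambda\bar\lambda'=1$.

1. The conjugacy class of the exponential of a nilpotent element accumulates at the identity, so Lemma 1.2 applies.

A split Cartan subalgebra is spanned by coroots, and by Lemma 1.1 its exponential preserves a maximal nonnegative subspace. It therefore suffices to treat the diagonal one-parameter subgroup $A$ of $\widetilde{\mathrm{SL}}_2(\mathbb R)$.

The connected triangular subgroup $R\supset A$ preserves a maximal nonnegative subspace $L$. Let $L_\theta\subset L$ be the sum of the generalised weight spaces of $A$ whose exponents have imaginary part $\theta\neq 0$. It is $R$-invariant. If $w$ is any lift of the Weyl element, the exponents on $wL_\theta$ have imaginary part $-\theta$, so $wL_\theta\perp L_\theta$. The union of the sets $RwR$ is dense. Hence the translates of $L_\theta$ span an isotropic subspace, which is finite-dimensional. But $A$ has real exponents in finite-dimensional representations of $\widetilde{\mathrm{SL}}_2(\mathbb R)$. Thus $L_\theta=0$.

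2. An elliptic element lies in a profinite group, which acts through a finite group on an invariant maximal positive subspace.

Let $a$ be hyperbolic, and let $R$ be the stabiliser of its attracting end. This group is amenable. By Lemma 1.1, there is a finite-dimensional $R$-invariant subspace $F$ containing a maximal nonnegative subspace invariant under a power of $a$.

The elliptic elements of $R$ form an increasing union of conjugate profinite groups. Their images in $\mathrm{GL}(F)$ are finite and have the same order, so they coincide. The image of $R$ is therefore finite-by-cyclic. Let $w$ exchange the ends of the axis of $a$. For a sufficiently divisible power $b$ of $a$, the operator $b|_F$ commutes with $R$, and $w^{-1}bw=b^{-1}$ on $F$.

Let $F_\lambda$ be a generalised eigenspace of $b|_F$ with $\lambda$ not real. Then $wF_\lambda\perp F_\lambda$. By 2-transitivity $RwR$ is dense, so the translates of $F_\lambda$ span a finite-dimensional isotropic subspace. The action on it has open kernel, and hence finite image by simplicity. Every eigenvalue of $b|_F$ is thus real or a root of unity. ∎

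**Proposition 3.3.** *For each $\gamma\in\Gamma$, the phases of $\gamma$ in all representations of $\Gamma$ on Pontryagin spaces form a countable set.*

**Proof.** There are only countably many choices for $\Gamma'$ and the $\sigma_i$ in (3), and determinants on $\Gamma'$ have finite order. So $\gamma$ has only countably many eigenvalues in finite-dimensional representations. By (2), it remains to consider an infinite-dimensional irreducible $W$, attached to some $G_i$.

Conjugation gives a continuous homomorphism from $G_i$ to the discrete group $\operatorname{Out}(C)$, which must be trivial. Thus $H=CH'$, where $H'$ is the centraliser of $C$. The group $C\cap H'$ is central in $H$. It consists of scalars, because every isometry has an eigenvector and $W$ is irreducible.

We next find a central extension $\tilde G_i$ of $G_i$ with a lift $\sigma:\tilde G_i\to\mathbb TH'$, where $\mathbb T$ is the group of unit scalars. For a Lie factor, take the universal cover. For a tree factor, $G_i$ is edge-transitive without inversions [BM], so $\mathbb TH'$ is the amalgam of two compact vertex stabilisers. Each preserves a positive subspace of dimension $q$. The two determinants agree on the edge stabiliser, by orthogonal projection. They define a character of $\mathbb TH'$ equal to $\zeta^q$ on scalars $\zeta$. Its kernel is a finite central extension $\tilde G_i$.

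Let $\tilde\Gamma$ be the pullback of this extension to $\Gamma$. It has finite abelianisation by (S1). We have
$$\rho(\gamma)=c(\tilde\gamma)\,\sigma(\tilde\gamma_i),$$
where $c:\tilde\Gamma\to\mathbb TC\subset\mathrm U(q)$ is a homomorphism commuting with $\sigma$. Its projective class belongs to a countable list, and $\det c$ has finite order. So the eigenvalues of $c(\tilde\gamma)$ lie in a countable set independent of $W$. Decomposing $W$ into their eigenspaces, we see that each phase of $\rho(\gamma)$ is one of these eigenvalues times a phase of $\sigma(\tilde\gamma_i)$.

For a tree factor, Lemma 3.2 finishes the proof. For a Lie factor, the centre of $\tilde G_i$ acts by the scalars $c^{-1}$, which have bounded finite order. So $\sigma$ factors through a finite cover of $G_i$. Write the Jordan decomposition of $\tilde\gamma_i$ in that cover, and let $e$ be its elliptic part. By Lemmas 1.1 and 3.2, $\tilde\gamma_i^{\,m}$ and $e^m$ have the same phases for some $m\geq 1$. These are values of characters of the compact abelian Lie group $\overline{\langle e\rangle}$. There are only countably many covers, characters and integers $m$. ∎

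### 3.3. Representations with trivial phases

**Proposition 3.4.** *Suppose that all phases of all elements of $\Gamma$ on $V$ equal $1$. Then $\Gamma$ acts trivially on the subspace $N$ of (2). Each $W_j$ extends to a continuous representation of some $G_i$, in which every compact subgroup fixes a maximal positive subspace pointwise.*

**Proof.** On $N$ all eigenvalues are positive. In each tensor product (3) occurring in its semisimplification, the ratios of eigenvalues of every $\sigma_i$ are therefore positive. This makes $\sigma_0$ trivial. By density it makes each other $\sigma_i$ trivial on compact subgroups of $G_i$, hence trivial. The semisimplification thus has finite image, and it is trivial by positivity. So $\Gamma$ acts unipotently on $N$. Since its abelianisation is finite, it acts trivially.

Let $W=W_j$ be finite-dimensional, and suppose that two factors, say $\sigma_1$ and $\sigma_2$, are nontrivial in one of its summands (3). Choose a nontrivial $a\in G_1$ in a connected split torus, and an elliptic $g\in G_2\setminus\{1\}$. By the Howe–Moore theorem, $a$ is mixing on $G/\Gamma'$. For any small neighbourhood $O$ of the identity in $G$ and all large $n$, we can thus find $\gamma\in\Gamma'\cap Oa^ngO$.

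Two eigenvalues $\beta,\beta'$ of $\sigma_2(\gamma_2)$ then have ratio close to a fixed point of $\mathbb T\setminus\{1\}$. Two eigenvalues $\alpha,\alpha'$ of $\sigma_1(\gamma_1)$ have $|\alpha/\alpha'|$ arbitrarily large, because the normalised powers of $\sigma_1(a)$ converge to a projection of less than full rank. Up to a common scalar, $\rho(\gamma)$ has the two pairs of eigenvalues $(\alpha\beta,\alpha\beta')$ and $(\alpha'\beta,\alpha'\beta')$. Each pair contains a number which is not a positive real, and such an eigenvalue has modulus one. This is impossible for large $|\alpha/\alpha'|$.

So each summand involves at most one factor $G_i$. The summands are conjugate under $\Gamma$, so this factor is the same for all of them. It follows that $W$ is attached to a factor. For infinite-dimensional $W$, this is Proposition 3.1.

In both cases, Lemma 1.2 shows that all phases on $H$ equal $1$. A compact subgroup of $H$ therefore fixes pointwise any maximal positive subspace that it preserves. In particular, the fixed vectors of $C$ form a nonzero invariant subspace. Hence $C$ is trivial and $H\cong G_i$. ∎

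## 4. Actions fixing the boundary

### 4.1. The Lie factors

Let $X_i=G_i/K_i$ be the symmetric space of a Lie factor, with base point $o$. Call a nontrivial irreducible representation of $G_i$ of finite nonzero index *spherical* if $K_i$ fixes a maximal positive subspace pointwise.

We shall use the following maximum principle twice. For some $C_0$, the function $\psi_\kappa=\exp\big(\kappa\sqrt{1+d(o,\cdot)^2}\big)$ satisfies $\Delta\psi_\kappa\le(\kappa^2+C_0\kappa)\psi_\kappa$ for all $\kappa>0$. Suppose that the coordinates of a vector-valued function $f$ are eigenfunctions of $\Delta$ with real eigenvalues at least $\lambda$. Then $\Delta|f|\ge\lambda|f|$ where $f\ne0$. Consequently,

$$|f|/\psi_\kappa\ \text{ has no positive local maximum if }\ \kappa^2+C_0\kappa<\lambda.\tag{7}$$

Let $W$ be spherical. The algebra of compactly supported bi-$K_i$-invariant functions is commutative and closed under adjoints. Apply Lemma 1.1 to the divisible abelian group of exponentials of its skew-adjoint elements. We obtain a common eigenvector $e\in W^{K_i}$. By irreducibility, $W^{K_i}=\mathbb Ce$. Thus $W$ has index one, and we may assume $Q(e)=1$.

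The orbit map $x\mapsto e_x$ on $X_i$ is smooth and satisfies $\Delta e_x=\lambda e_x$ for some $\lambda$. By $K_i$-invariance, its derivative is orthogonal to $e_x$ and is a homothety for $-Q$. Differentiating $Q(e_x)=1$ twice shows that $\lambda>0$ and that the ratio of the homothety is $\sqrt{\lambda/\dim X_i}$. Now $|Q(e_x,e_o)|$ is the hyperbolic cosine of the distance between the two positive lines, so
$$|Q(e_x,e_o)|\le\exp\big(\sqrt{\lambda/2}\,d(o,x)\big).$$
Taking $\kappa=\sqrt{3\lambda/4}$ in (7), we see that $\lambda$ is bounded independently of $W$. For the norm (1) defined by $e$, and for $g,x,y$ in given compact sets, we conclude that

$$\|g\|\le C,\qquad\|e_x-e_y\|\le C\sqrt\lambda\,d(x,y),\tag{8}$$

with $C$ independent of $W$.

**Proposition 4.1.** *There is a finite set $F\subset\Gamma$ with the following property. If $w$ belongs to a finite orthogonal sum of spherical representations of Lie factors, and the span of $Fw$ is nonnegative, then $w=0$.*

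**Proof.** Otherwise there are counterexamples $w_n$ for finite sets exhausting $\Gamma$. Use the norms (1) defined by the span $P$ of the vectors $e$. Let $S$ be a finite generating set. Since $w_n$ is not fixed, we may assume that
$$\max_{s\in S}\|sw_n-w_n\|=1,$$
and that the maximum is attained at the same $s$ for all $n$. Put $u_n=(s-1)w_n$. For each fixed $\xi\in\mathbb C\Gamma$ and large $n$, nonnegativity gives

$$\|\xi u_n\|\le\sqrt2\,\|(\xi u_n)_P\|.\tag{9}$$

Let $f_n^i(x)$ be the vector with coordinates $Q(u_n,e_x)$, one for each summand belonging to $G_i$. By (8), these functions are locally uniformly bounded and Lipschitz.

*The functions have a definite part with $\lambda$ bounded below.* The augmentation ideal $I$ of $\mathbb C\Gamma$ equals $I^2$, since the abelianisation is finite. Write $s-1=\sum\xi_l\eta_l$ with $\xi_l,\eta_l\in I$. In each summand,
$$Q(u_n,e)=\sum Q(\eta_lw_n,\xi_l^*e).$$
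The norms $\|\eta_lw_n\|$ are bounded, and $\|\xi_l^*e\|=O(\sqrt\lambda)$ by (8). So the summands with $\lambda<\lambda_0$ together contribute $O(\sqrt{\lambda_0})$ to $(u_n)_P$. Fix $\lambda_0>0$ small. By (9), after passing to a subsequence, there is an $i$ for which the part $\tilde f_n$ of $f_n^i$ with $\lambda\ge\lambda_0$ has $|\tilde f_n(o)|$ bounded away from zero.

*The functions grow subexponentially in the limit.* By cocompactness, there is a set $\Omega\subset\Gamma$, bounded in all factors other than $G_i$, such that the points $\gamma_io$, $\gamma\in\Omega$, are coarsely dense in $X_i$. Fix $\gamma\in\Omega$, and put
$$u'=\gamma^{-1}u_n,\qquad A=|f_n^i(\gamma_io)|.$$
The following estimates hold for large $n$, with constants independent of $\gamma$ and $n$. The components of $u'$ belonging to the other factors are bounded, so (9) gives $\|u'\|\le\sqrt2A+C$.

Suppose that $g\in\Gamma$ and that $g_i$ moves a given point $y\in X_i$ by at most $\eta\le1$. Use (9) for $(g-1)u'$, with the positive subspace and norm obtained by replacing $e_o$ by $e_y$ in the summands belonging to $G_i$. Together with (8), this gives
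$$\|(g-1)u'\|\le C_y\eta A+C_{g,y}.$$

Every element of $G_i$ is a product of elements with fixed points in $X_i$, and each of these can be approximated by projections of elements of $\Gamma$. Hence, for any $\varepsilon>0$, the $g_i$ for which the $G_i$-component of $(g-1)u'$ has norm at most $\varepsilon A+C_g$ are dense in $G_i$. Taking finitely many such $g$ and using (8), we obtain, for any $R$ and $\varepsilon$,
$$|f_n^i(x)|\le(1+\varepsilon)|f_n^i(\gamma_io)|+C_{R,\varepsilon}\qquad\text{when }d(x,\gamma_io)\le R.$$
Iterate this along chains of points $\gamma_io$ with $\gamma\in\Omega$. For every $\varepsilon>0$ we get
$$\limsup_n|f_n^i(x)|\le C_\varepsilon e^{\varepsilon d(o,x)},$$
locally uniformly in $x$.

Choose $\kappa$ with $\kappa^2+C_0\kappa<\lambda_0$. For a large ball about $o$ and then large $n$, the function $|\tilde f_n|/\psi_\kappa$ is smaller on the boundary than at the centre. This contradicts (7). ∎

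### 4.2. The tree factors

Let $\Gamma$ act on $D$, fixing $\partial D$ pointwise and preserving a probability measure $\mu$ without atoms. Assume that the set of global fixed points has measure zero.

For each $p$, apply Theorem B, and let $V$ be the completion of $(E,Q_M)$. By Lemma 1.2 and Proposition 3.3, the phases of any $\gamma$ for $Q_t$ vary continuously in a countable set. They are therefore constant, and they equal $1$ by property 1. So Proposition 3.4 applies to $V$. For a tree factor $G_i$, let $p_i$ be the total index of the nontrivial summands of (2) belonging to $G_i$.

**Proposition 4.2.** *As $p\to\infty$, we have $p_i=o(p)$.*

**Proof.** Let $U\subset G_i$ be a compact open subgroup, and let $\Lambda=\{\gamma:\gamma_i\in U\}$. This group is commensurated by $\Gamma$. It is finitely generated, being a cocompact lattice in $U\times\prod_{j\ne i}G_j$.

We claim that almost every $\Lambda$-orbit is infinite. The set of points $x$ with finite $\Lambda$-orbit is $\Gamma$-invariant. For such $x$, the closure $H_x$ of the projection of the stabiliser $\Gamma_x$ to $G_i$ is open. By the Howe–Moore property of $G_i$ [BM], it is compact or equal to $G_i$. There are countably many compact open subgroups, and each has infinitely many $\Gamma$-conjugates. Invariance of $\mu$ thus forces $H_x=G_i$ for almost every such $x$. Then $\Gamma=\Lambda\Gamma_x$, so the $\Gamma$-orbit of $x$ is finite.

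A finite orbit gives a homomorphism from $\Gamma$ to a braid group. Pure braid groups are locally indicable and braid groups are torsion-free, so this homomorphism is trivial by (S1). Thus $x$ is a global fixed point, which proves the claim.

Fix $n$ and $\varepsilon>0$. An aperiodic measured equivalence relation contains a subrelation whose classes have $n$ elements [KM, §7]. By regularity, there are finitely many compact sets $A_j$ and elements $\lambda_{j1},\dots,\lambda_{jn}\in\Lambda$ such that the sets $\lambda_{jl}A_j$ are disjoint and have total measure greater than $1-\varepsilon$. Enlarge the $A_j$ to small open sets, and fill most of these with finitely many disjoint closed discs. We may thus assume that the $A_j$ are closed discs, and that the interiors of their translates have total measure greater than $1-\varepsilon$.

Let $J$ be the augmentation ideal of $\mathbb C\Lambda$, and let $b=\dim\mathbb C\Lambda/J^2$, which is finite. By Theorem B, the positive subspaces $\lambda_{jl}P_{A_j}$ are mutually orthogonal, and can be chosen of total dimension at least $(1-\varepsilon)p-O(1)$. For each $j$, the combinations of $\lambda_{j1},\dots,\lambda_{jn}$ which lie in $J^2$ form a space of dimension at least $n-b$. Hence $J^2V$ has index at least
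$$(1-b/n)(1-\varepsilon)p-O(1).$$

On the other hand, $JV\subset N^\perp$, because $\Gamma$ fixes $N$. By Proposition 3.4, $\Lambda$ fixes pointwise a positive subspace of $N^\perp/N$ of dimension $p_i$. The image of $J^2V$ is orthogonal to it, so $J^2V$ has index at most $p-p_i$. Since $n$ and $\varepsilon$ are arbitrary, the proposition follows. ∎

### 4.3. End of the proof for a fixed boundary

**Proposition 4.3.** *Let $\Gamma$ act on $D$, fixing $\partial D$ pointwise and preserving a finite measure $\mu$ without atoms. Then $\Gamma$ fixes every interior point of the support of $\mu$.*

**Proof.** Suppose that the open set $O$ of interior points of the support which are not global fixed points is nonempty. Replace $\mu$ by its normalised restriction to $O$, so that §4.2 applies.

By Baire's theorem, some $x\in O$ lies on the boundary of the fixed set of no element of $\Gamma$. Choose $\gamma_0$ moving $x$. Let $F\ni1$ be given by Proposition 4.1, and put $F'=F\cup F\gamma_0$. Choose a closed disc $B\subset O$ around $x$ so small that every element of $F'^{-1}F'$ either is the identity on $B$ or sends $B$ to a disjoint disc.

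For large $p$, the subspace $P_B\subset V$ can be chosen of dimension at least $cp$, where $c>0$ does not depend on $p$. For $0\ne v\in P_B$, put $u=(\gamma_0-1)v\in N^\perp$. By Theorem B, any two vectors of $F'v$ are proportional or orthogonal. So the span of $Fu$ is nonnegative, and $Q(u)=2Q(v)>0$.

The component of $(\gamma-1)v$ in a trivial summand of (2) is an additive homomorphism in $\gamma$, and so it vanishes. Let $P'$ be a maximal positive subspace of the sum of the nontrivial summands belonging to tree factors. By Proposition 4.2, the requirement $Fu\perp P'$ imposes $o(p)$ linear conditions on $v$. For large $p$, some $v\ne0$ satisfies it.

Let $w$ be the component of $u$ in the sum of the spherical summands. For $\xi\in\mathbb C\Gamma$ supported in $F$, the remaining part of $\xi u$ is nonpositive. Hence $Q(\xi w)\ge Q(\xi u)\ge0$, and $Q(w)>0$. This contradicts Proposition 4.1. ∎

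## 5. Actions moving the boundary

Let $\Gamma$ act on a closed disc $D_0$, preserving an area $\mu$. We may pass to the subgroup preserving orientation, and assume that $\mu$ is a probability measure on the interior. The lifts to $\mathbb R$ of the boundary maps form a central extension $\hat\Gamma$ of $\Gamma$ by an infinite cyclic group $\langle z\rangle$.

Let a lift $\tilde g$ act on $\mathbb R/\mathbb Z\times\mathbb R$ by
$$(x,y)\longmapsto(\tilde g(x),\,y+\tilde g(x)-x).$$
Attach the end $y=-\infty$ to $\partial D_0$ by the coordinate $x$. Compactify the other end by a circle with the invariant coordinate $x-y$. We obtain an action of $\hat\Gamma$ on a larger disc $D$ which fixes $\partial D$ and preserves $\mu$. The element $z$ is the identity on $D_0$, and is isotopic in the collar to a Dehn twist.

For diffeomorphisms, the next lemma follows from Tsuboi's relation between the Calabi invariant and the Euler class [Ts]. The idea of replacing the Calabi invariant by quasimorphisms of relatively small defect appears in [CHMSS], where they come from Floer theory.

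**Lemma 5.1.** *The element $z$ has infinite order in the abelianisation of $\hat\Gamma$.*

**Proof.** Apply Theorem B on $D$. Positivity is an open condition, and for each $t$ the positive subspaces of dimension $p$ form a connected set. So we can choose a continuous path of $Q_t$-positive subspaces $P_t$ of dimension $p$, inside a finite-dimensional subspace of $E$, with $P_0$ fixed pointwise by $\hat\Gamma$.

Let $(A\ \ B)$ be the first row of the block matrix of $g\in\hat\Gamma$ on $P_t\oplus P_t^\perp$. Since $AA^*-BB^*=1$, the block $A$ is invertible and $\|A^{-1}B\|<1$. Let $\theta_t(g)$ be the argument of $\det A$ which is continuous in $t$ and vanishes at $t=0$. For the graph $L$ of a contraction $Z:P_t\to P_t^\perp$, put
$$j_t(g,L)=\theta_t(g)+\operatorname{Im}\operatorname{tr}\log(1+A^{-1}BZ).$$
This is an argument of $\det(A+BZ)$, and it differs from $\theta_t(g)$ by at most $p\pi/2$.

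The identity $j_t(gh,L)=j_t(g,hL)+j_t(h,L)$ holds modulo $2\pi$. It holds exactly, by continuity first in $t$ for $L=P_t$, and then in $L$. Hence $\theta_t$ is a quasimorphism of defect at most $p\pi/2$. Its homogenisation $\tau_t(g)=\lim\theta_t(g^m)/m$ is continuous in $t$, since the limit is uniform. It equals $j_t(g,L)$ whenever $gL=L$, so $e^{i\tau_t(g)}$ is the product of the phases of $g$.

Let $t\notin\pi\mathbb Z$ and $n=\lfloor t/\pi\rfloor$. The twist $z$ changes the two tails of a vector carried by a disc in $D_0$ by loops winding in opposite directions around the mass $t$. By (6), it acts on the $n$-dimensional space $P_{D_0}$ as $e^{\pm2it}$, with a fixed sign. It also fixes the vertical cuts avoiding $D$, whose span has index $p-n$ by Lemma 2.1. This accounts for all its phases. Therefore
$$|\tau_M(z)|=2\int_0^M\lfloor t/\pi\rfloor\,dt\sim\pi p^2.$$
If a nontrivial power of $z$ were a product of commutators, the bound on the defect would give $|\tau_M(z)|=O(p)$. ∎

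**Proof of Theorem A.** Since $\hat\Gamma$ is finitely generated, Lemma 5.1 gives a homomorphism $\hat\Gamma\to\mathbb Z$ which does not vanish on $z$. Its kernel maps isomorphically onto a subgroup of finite index in $\Gamma$. That subgroup is again a cocompact irreducible lattice, and it acts on $D$ fixing the boundary. By Proposition 4.3, it acts trivially on $D_0$. The second assertion of the theorem is a special case of Proposition 4.3. ∎

**Proof of the Corollary.** On a planar surface, pass to a subgroup of finite index preserving each boundary circle, and collapse all but one of these circles to points. The area of the interior gives an area on the resulting disc, and Theorem A applies. An action on the Möbius band lifts to its orientation cover, the annulus.

On the sphere, the components of the complement of the continuum are open discs of positive area. So a subgroup of finite index preserves one of them, and acts on its prime end compactification. By Theorem A, a further subgroup of finite index fixes that component pointwise. Remove a small open disc from the component and apply Theorem A again. ∎
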